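\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\qed}{\quad$\Box$\medskip}
\newcommand{\ep}{\epsilon}
\newcommand{\CM}{{\cal M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}

\title{The optimal constant in the concentration of eigenvalues of random symmetric matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the largest eigenvalue of a symmetric matrix with independent entries in $[-1,1]$ deviates from its mean by $t$ with probability at most $e^{-(1/4-o(1))t^2}$, uniformly in the order of the matrix and in the distributions of the entries. The constant $1/4$ is optimal for both tails. The same bound holds for the $k$-th eigenvalue once $t$ is large compared with $\log\log k$. Concentration of convex functions cannot give more than $1/16$. We use instead a coupling which preserves only the first two moments of the entries.
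\end{abstract}

\section{Introduction}

This paper is about the eigenvalues of a real symmetric random matrix whose entries are only known to be independent and bounded. Write $\delta_1(A)\ge\dots\ge\delta_n(A)$ for the eigenvalues of a symmetric matrix $A$, and put $\lambda_1=\max(|\delta_1|,|\delta_n|)$ and $\lambda_2=\max(|\delta_2|,|\delta_n|)$. Our starting point is the following result from \cite{KV}.

\medskip
\noindent{\bf The Krivelevich--Vu inequality.}
{\em For some absolute constants $c,t_0>0$, every symmetric matrix $A$ with independent entries $a_{ij}\in[-1,1]$, $i\le j$, satisfies
$$\Pr[|\lambda_1(A)-E\lambda_1(A)|\ge t]\le e^{-ct^2}\qquad(t>t_0),$$
and likewise for $\delta_1(A)$ and $\delta_n(A)$.}
\medskip

The proof, by Talagrand's inequality \cite{Tal}, gives every $c<1/32$. Krivelevich and Vu showed that the order $t^2$ is correct, and asked for a better understanding of how tight their bound is. To our knowledge, the best constant available in this generality is $1/16$. It follows from Samson's inequality for convex functions \cite{Sam}; see also Maurer \cite{Mau}. For $\delta_k$, Alon, Krivelevich and Vu \cite{AKV} obtained the exponent $t^2/(32k^2)$ and conjectured that $\delta_k$ is as concentrated as $\delta_1$. Meckes \cite{Mec} improved the exponent to $ct^2/k$.

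For Gaussian entries of variance at most one, Gaussian concentration gives the exponent $t^2/4$. Bounded entries are known to behave like Gaussian ones in other respects. The large deviation principle of Guionnet and Husson \cite{GH} treats certain Wigner matrices for $t$ of order $\sqrt n$. The universality theorems of Brailovskaya and van Handel \cite{BvH} are very general, but their error terms grow with $n$.

Our aim is to find the optimal constant with no further assumption on the entries. In fact we allow a slightly wider model. From now on the $a_{ij}$, $1\le i\le j\le n$, are independent, each takes its values in an interval of length 2, which may depend on $i,j$, and $a_{ji}=a_{ij}$.

\begin{theorem}\label{th1}
There is an absolute constant $C$ such that, if $\lambda$ is any of $\lambda_1(A)$, $\delta_1(A)$, $\delta_n(A)$, then for all $t\ge0$
\begin{equation}\label{main}
\Pr[|\lambda-E\lambda|\ge t]\le\exp\Big(-\frac{t^2}{4}+Ct^{23/12}\Big).
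\end{equation}
\end{theorem}

For each $t\ge1$, either tail can be as large as $ct^{-1}e^{-t^2/4}$, already with $\pm1$ entries. Thus the Krivelevich--Vu inequality holds for every $c<1/4$ and for no $c>1/4$.

The second theorem gives the same constant throughout the spectrum.

\begin{theorem}\label{th2}
There is an absolute constant $C$ such that for all $1\le k\le n$ and $t\ge0$
$$\Pr\big[|\delta_k(A)-E\delta_k(A)|\ge t+C\log\log(k+15)\big]\le\exp\Big(-\frac{t^2}{4}+Ct^{23/12}\Big).$$
The bound also holds with $\delta_{n+1-k}(A)$ in place of $\delta_k(A)$.
\end{theorem}

Here too $1/4$ is optimal, for every $k$.

An argument that uses only convexity and the Lipschitz constant of $\lambda_1$ cannot go beyond $1/16$ (see Section 5). We follow Marton's transportation method \cite{Mar}, but we do not couple a tilted matrix with a copy of $A$. We couple it with a matrix whose entries merely have the right conditional means and variances. This is much cheaper, and a Lindeberg argument shows that the eigenvalues hardly notice the difference. Lindeberg's method was applied to random matrices by Chatterjee \cite{Cha}, and replacing the entries in random order is akin to the interpolation of Knowles and Yin \cite{KY}.

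Section 2 lists some consequences. Theorems \ref{th1} and \ref{th2} are proved in Sections 3 and 4, and Section 5 has remarks and open questions.

The letters $c,C$ denote positive absolute constants, which may change from line to line. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $N_A(I)$ for the number of eigenvalues of $A$ in an interval $I$.

\section{Consequences}

The right side of (\ref{main}) is at least 1 for $t\le(4C)^{12}$. Hence a constant factor in front, or a constant shift of $t$, can be absorbed by increasing $C$. It is therefore enough to prove (\ref{main}) around any deterministic center, since that center is then within a constant of the mean. It follows that (\ref{main}) survives bounded perturbations, absolute values, and the maximum of two variables. In particular, Theorem \ref{th2} gives the optimal form of the second theorem of \cite{KV}.

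\begin{coro}
Inequality (\ref{main}) holds for $\delta_2(A)$ and $\lambda_2(A)$, whatever the expectations of the entries.
\end{coro}

Rescaling gives the following statement, which includes $G(n,p)$ for every $p=p(n)$.

\begin{coro}
Let $A$ be the adjacency matrix of a random graph with independent edges, and let $\lambda$ be any of $\delta_1,\delta_2,\delta_n,\lambda_2$. Then
$\Pr[|\lambda-E\lambda|\ge t]\le\exp(-t^2+Ct^{23/12})$.
\end{coro}

\begin{coro}\label{rect}
Inequality (\ref{main}) holds for the norm of a rectangular matrix $B$ whose entries are independent and lie in intervals of length 2. The constant $1/4$ is optimal in this class too.
\end{coro}

\Proof Apply Theorem \ref{th1} to $\left(\begin{smallmatrix}0&B\\B^T&0\end{smallmatrix}\right)$. For optimality, let $B$ be a single row of $n$ entries, each equal to 2 with probability $u/n$ and to 0 otherwise. As $n\to\infty$, $\|B\|$ tends in distribution to $2\sqrt S$, where $S$ is Poisson with mean $u$, and the means converge. For large $u$, the variable $2\sqrt S$ has mean $(2+o(1))\sqrt u$ and vanishes with probability $e^{-u}$. \qed

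For rectangular Gaussian matrices with variances at most one the constant is $1/2$. So bounded entries do not always inherit the Gaussian constant, although in the symmetric model they do.

\section{Proof of Theorem \ref{th1}}

Divide $A$ by 2, so that the entries lie in intervals of length 1. Replacing the diagonal by its expectation moves each eigenvalue by at most 1, so we assume that the diagonal is deterministic. A {\em coordinate} is a pair $e=\{i,j\}$, $i\ne j$, for which $a_e=a_{ij}$ is not constant. Let $\mu_e$, $p_e$ and $\sigma_e^2$ be the law, mean and variance of $a_e$. Let $m$ be the number of coordinates and $\mu=\prod_e\mu_e$ the law of $A$. The matrix $U_e$ has ones in positions $(i,j)$ and $(j,i)$, and zeros elsewhere.

We first recall our tools; see \cite{BLM}. Write $D(\nu\|\mu)$ for relative entropy. We use its convexity, the chain rule, Pinsker's inequality $D\ge2d_{TV}^2$, and
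\begin{equation}\label{dv}
E_\nu f\le D(\nu\|\mu)+\log E_\mu e^f .
\end{equation}
Together with Bernstein's bound on the exponential moment, (\ref{dv}) gives
\begin{equation}\label{bern}
|E_\nu f-E_\mu f|\le\sqrt{2\Var_\mu(f)\,D(\nu\|\mu)}+\|f-E_\mu f\|_\infty D(\nu\|\mu).
\end{equation}
These facts hold for any two probability measures. Since $\mu$ is a product, we also have
\begin{equation}\label{tens}
D(\nu\|\mu)\le J(\nu):=\sum_eE_\nu D\big(\nu(a_e\in\cdot\mid\mbox{all other entries})\,\big\|\,\mu_e\big).
\end{equation}
Finally, Talagrand's inequality gives $\Pr[|f-Ef|\ge u]\le Ce^{-cu^2/L^2}$ for every convex $L$-Lipschitz function $f$ of the entries.

Fix an index $k$. Theorem \ref{th1} needs only $k=1$ and $k=n$, but we keep $k$ arbitrary for later use. Fix a smooth nondecreasing function $\varphi$ which is 0 on $(-\infty,0]$ and 1 on $[1,\infty)$, and put
$$F_{y,h}(A)=\tr\varphi\Big(\frac{A-y}{h}\Big),\qquad T_{y,h}(A)=\varphi\big(F_{y,h}(A)-k+1\big).$$
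If $\delta_k\le y$, then $F_{y,h}\le k-1$ and $T_{y,h}=0$. If $\delta_k\ge y+h$, then $F_{y,h}\ge k$ and $T_{y,h}=1$.

For $K\ge1$ let
$$\CM_K=\{\nu: D(\nu\|\mu)\le K\},\qquad N^*(I)=\sup_{\nu\in\CM_K}E_\nu N_A(I).$$
Call a triple $(K,a,b)$ {\em admissible} if both events $\delta_k\le a$ and $\delta_k\ge b$ have probability at least $e^{-K}$. For such a triple and $x\ge0$, set $M(x)=N^*([a+x,b-x])$, which is 0 if the interval is empty.

The proof rests on three lemmas, in which $h_0$ is a large absolute constant.

\begin{lemma}\label{gibbs}
Let $h\ge h_0$, let $f$ be $F_{y,h}$ or $T_{y,h}$, and let $\nu$ be the probability measure proportional to $e^{\theta f}\mu$. Then
$$J(\nu)\le C\theta^2h^{-2}e^{C|\theta|/h^2}\,E_\nu N_A([y-4h,y+4h]).$$
\end{lemma}

\begin{lemma}\label{few}
For every admissible triple, every $x\ge0$ and every $h\ge h_0$,
\begin{align}
M(1)&\le C\big(K+\min(k,n+1-k)\big),\label{start}\\
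M(x+5h)&\le C\big(\sqrt{KM(x)}/h+K/h^2\big).\label{rec}
\end{align}
\end{lemma}

\begin{lemma}\label{coupling}
Let $K$ be large, $\ep=K^{-1/24}$ and $h=\ep\sqrt K$. Suppose that $\nu\in\CM_K$ and $y$ satisfy
$$J(\nu)\le Ke^{C/\ep^2},\qquad N^*([y-5h,y+5h])\le C/\ep^2 .$$
Then there are random symmetric matrices $Y,Z$ with the same diagonal such that $Y$ has law $\nu$ and
\begin{align}
|ET_{y,h}(Z)-E_\mu T_{y,h}|&\le C'\ep,\label{lind}\\
E\,\delta_1(Y-Z)&\le(1+C'\ep)\sqrt K,\label{norm}
\end{align}
where $C'$ depends only on $C$.
\end{lemma}

Let us deduce the theorem. Let $C_0$ be a large absolute constant, and let $\ell\ge1$ be a number such that
\begin{equation}\label{ell}
M(\ell)\le C_0K\quad\mbox{for every admissible triple.}
\end{equation}
We shall show that
\begin{equation}\label{goal}
\Pr[|\delta_k-E\delta_k|\ge t+8\ell]\le\exp(-t^2+Ct^{23/12}).
\end{equation}
By (\ref{start}) we may take $\ell=1$ when $k=1$ or $k=n$. Theorem \ref{th1} then follows from (\ref{goal}) and the first paragraph of Section 2.

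Let $K,\ep,h$ be as in Lemma \ref{coupling}. Suppose that $\Pr[\delta_k\le a]\ge q\ge1/2$ and $\Pr[\delta_k\ge b]\ge e^{-K}$. We claim that
\begin{equation}\label{quant}
b-a\le(1+C\ep)\sqrt K/q+2\ell .
\end{equation}

Choose $g_0\in[h_0,2h_0)$ so that the sequence $g_j=2^jg_0$ contains $h$. Put $x_0=\ell$, $x_{j+1}=x_j+5g_j$ and $u_j=M(x_j)g_j^2/K$. Then $u_0\le C$ by (\ref{ell}), and $u_{j+1}\le C(\sqrt{u_j}+1)$ by (\ref{rec}). So the $u_j$ are bounded, and
$$M(\ell+5h)\le CK/h^2=C/\ep^2 .$$
Set $y_1=a+\ell+10h$ and $y_2=b-\ell-10h$. We may assume $y_2>y_1+h$, as otherwise (\ref{quant}) is clear. Then $N^*([y_i-5h,y_i+5h])\le C/\ep^2$ for $i=1,2$.

Let $\nu$ be proportional to $\exp(2KT_{y_2,h})\mu$. The normalizing constant is at least $e^K$. Hence the density is at most $e^K$, so $\nu\in\CM_K$, and also $\nu(\delta_k\le y_2)\le e^{-K}$. Lemma \ref{gibbs} gives $J(\nu)\le Ke^{C/\ep^2}$. Apply Lemma \ref{coupling} with $y=y_1$. By (\ref{lind}),
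$$\Pr[\delta_k(Z)\ge y_1+h]\le ET_{y_1,h}(Z)\le1-q+C\ep .$$
By Weyl's inequality, with probability at least $q-C\ep$ we therefore have
$$\delta_1(Y-Z)\ge\delta_k(Y)-\delta_k(Z)\ge y_2-y_1-h .$$
Since $Y-Z$ has trace zero, $\delta_1(Y-Z)\ge0$ always. So (\ref{norm}) and Markov's inequality give (\ref{quant}).

Let $a_0$ be a median of $\delta_k$, and let $b(K)$ be the largest $b$ with $\Pr[\delta_k\ge b]\ge e^{-K}$. Then $\Pr[\delta_k>b(K)]\le e^{-K}$. Using (\ref{quant}) with $q=1/2$ and with $\log K$ in place of $K$, we get $b(\log K)\le a_0+3\sqrt{\log K}+2\ell$. Using it again with $a=b(\log K)$ and $q=1-1/K$, we get
$$b(K)\le a_0+\sqrt K+CK^{11/24}+4\ell$$
for all large $K$. The lower tail follows by considering $-A$ and the index $n+1-k$, for which (\ref{ell}) is the same condition. Integrating the two tails gives $|E\delta_k-a_0|\le C+4\ell$, and (\ref{goal}) follows. \qed

The proofs of Lemmas \ref{gibbs}--\ref{coupling} use two more lemmas. The first is deterministic and describes the effect of changing one entry. The second concerns measures on an interval.

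\begin{lemma}\label{entry}
Let $h\ge h_0$ and let $y$ be real. There are measurable functions $w_e\ge0$ on symmetric matrices with
$$\sum_ew_e(A)^2\le CN_A([y-4h,y+4h])$$
and the following property. If $f$ is $F_{y,h}$ or $T_{y,h}$, and $g(r)=f(A+rU_e)$, then
\begin{equation}\label{triv}
|g'(0)|\le Cw_e(A)/h,\qquad\sup_r|g^{(l)}(r)|\le C/h^l\quad(l=1,2,3).
\end{equation}
Moreover, for $|s|\le1$ and $|r|\le3$,
\begin{equation}\label{two}
|s|\big(|g'(r)|+|g''(r)|+h|g'''(r)|\big)\le\frac Ch\big(w_e(A)+w_e(A+sU_e)\big).
\end{equation}
\end{lemma}

\Proof The bounds for $T_{y,h}$ follow from those for $F_{y,h}$ by the chain rule. Put $B=(A-y)/h$ and $G(r)=\tr\varphi(B+rU_e)$, so that $g(r)=G(r/h)$. For $e=\{i,j\}$ and nonreal $z$, let $R(r,z)$ be the $(i,j)$ entry of $(z-B-rU_e)^{-1}$, and write $\eta=|{\rm Im}\,z|$. The Helffer--Sj\"ostrand formula \cite{Dav} gives
\begin{equation}\label{hs}
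G'(r)=2\varphi'(B+rU_e)_{ij}=\int\Psi(z)R(r,z)\,d^2z .
\end{equation}
Here $\Psi$ is a constant multiple of the $\bar\partial$-derivative of an almost analytic extension of $\varphi'$. It has compact support in $|z|<2$, satisfies $|\Psi|\le C\eta^5$, and integrates to zero against every function holomorphic in that disc. As $|\partial_r^lR|\le l!\,\eta^{-l-1}$, the first three derivatives of $G$ are bounded. This is the second part of (\ref{triv}).

Write $R(0,z)=P(z)+Q(z)$, where $Q$ is the contribution of the eigenvalues of $B$ in $[-4,4]$. Then $P$ is holomorphic in $|z|<4$, and $|P|\le1$ for $|z|\le3$. Define
$$w_e(A)=\sup_{|z|\le3,\ \eta>0}\eta^2|Q(z)| .$$
The mean value inequality on discs of radius $\eta/2$ gives $w_e(A)^2\le C\int_{|z|\le5}\eta^2|Q|^2d^2z$. The sum of $\eta^2|Q|^2$ over all pairs $i,j$ is a squared Frobenius norm, and is at most $N_B([-4,4])$. This bounds $\sum_ew_e^2$. Since $P$ does not contribute to (\ref{hs}), we also get $|G'(0)|\le Cw_e(A)$.

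Now let $0<|s|\le1/h$ and $|r|\le3/h$, and put $\omega=(w_e(A)+w_e(A+hsU_e))/|s|$. We show that
\begin{equation}\label{om}
|G''(r)|+|G'''(r)|\le C\omega .
\end{equation}
After rescaling, this gives the bounds on $g''$ and $g'''$ in (\ref{two}), and the bound on $g'$ follows by integration from 0. We may assume $\omega\le1$.

Let $\rho=R(0,z)$ and $S=(R(s,z)-\rho)/s$. Let $S_0$ be the same difference quotient formed from the holomorphic parts $P$ of $B+sU_e$ and of $B$. For $|z|\le3$,
$$|\rho-P|\le\omega\eta^{-2},\qquad|S-S_0|\le\omega\eta^{-2},\qquad|S|\le\eta^{-2}.$$
Thus $|S_0|\le2\eta^{-2}$. On $|z|=3$ we have $|z^2-9|=6\eta$, so the maximum principle for $(z^2-9)^2S_0$ gives $|S_0|\le3$ for $|z|\le2$.

The point is that $\rho$ and $S$ determine $R(r,z)$. Let $\chi$ be the principal minor of $(z-B)^{-1}$ on $\{i,j\}$. The formula for a rank two perturbation gives
$$R(r,z)=\frac{\rho+r\chi}{1-2r\rho-r^2\chi},\qquad\mbox{whence}\qquad(1+s\rho+s^2S)\chi=(1-2s\rho)S-2\rho^2 .$$
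So, if $h_0$ is large, then $R(r,z)=\Phi(r,s,\rho,S)$ whenever $|\rho|\le2$ and $|S|\le4$. Here $\Phi$ is a fixed rational function whose derivatives up to order three are bounded on this range. For $l=1,2$ and $|z|\le2$ it follows that
$$|\partial_r^lR(r,z)-\partial_r^l\Phi(r,s,P(z),S_0(z))|\le C\omega\eta^{-5}.$$
Indeed, the left side is at most $C\omega\eta^{-2}$ if $\eta^2\ge\omega$, and at most $C\eta^{-3}$ otherwise. The subtracted term is holomorphic in $z$, so (\ref{hs}) gives (\ref{om}). \qed

\begin{lemma}\label{oned}
Let $\alpha,\beta$ be probability measures on an interval of length 1. Let $\alpha$ have mean $p$ and standard deviation $\sigma>0$, and let $\beta$ have mean $p+d$ and standard deviation $\tau$. Put $\kappa=D(\beta\|\alpha)$.
\begin{enumerate}
\item We have $2d^2\le\kappa$ and $\frac32d^2+(\tau-\sigma)^2\le\kappa$.
\item If $\kappa\le\ep^2\sigma^2$ with $\ep\le1/2$, then $2d^2+2(\tau-\sigma)^2\le(1+C\ep)\kappa$.
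\item If $\tau\ge6\sigma$, then $2d^2+2\tau^2\le\kappa$.
\end{enumerate}
\end{lemma}

\Proof We may assume that the interval is $[-\frac12,\frac12]$ and that $\kappa<\infty$. Put $\rho^2=d^2+(\tau-\sigma)^2$.

1. Since $|d|\le d_{TV}$, the first bound is Pinsker's inequality. Let $r=\sqrt{d\beta/d\alpha}$, and let $\gamma\le\pi/2$ be the angle between the unit vectors $1$ and $r$ in $L^2(\alpha)$. Let $O$ be the rotation of their plane which takes $1$ to $r$, extended by the identity. Then $\|O-\cos\gamma\|\le\sin\gamma$. The operator $X$ of multiplication by $x$ has norm at most $1/2$, so $\|OX-XO\|\le\sin\gamma$. The vectors $OX1$ and $XO1=Xr$ have components $p$ and $p+d$ along $r$, and their components orthogonal to $r$ have lengths $\sigma$ and $\tau$. Therefore
$$\rho^2\le\sin^2\gamma=u-u^2/4,\qquad\mbox{where }u=E_\alpha(r-1)^2 .$$
Put $v=E_\alpha[\min(r,1)|r-1|]$. Then $d_{TV}=\frac12E_\alpha|r^2-1|=u/2+v$. Since $r\log r-r+1\ge(r-1)^2/(2\max(r,1))$,
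$$\kappa-u=E_\alpha[2r(r\log r-r+1)]\ge E_\alpha[\min(r,1)(r-1)^2]\ge v^2 .$$
Hence $\kappa\ge\rho^2+u^2/4+v^2\ge\rho^2+d^2/2$.

2. Every polynomial $f$ of degree at most two satisfies $\Var_\alpha f\le\frac14E_\alpha(f')^2$. This is clear for linear $f$, so it suffices to consider $f=(x-x_0)^2$. Its values lie in $[l^2,(l+1)^2]$ for some $l\ge0$. With $s=E_\alpha f=\frac14E_\alpha(f')^2$ we get
$$\Var_\alpha f\le((l+1)^2-s)(s-l^2)=s-(s-l(l+1))^2\le s .$$
Assume $\rho>0$ and take
$$f(x)=\frac d\rho(x-p)+\frac{\tau-\sigma}{\rho}\cdot\frac{(x-p)^2-\sigma^2}{2\sigma}.$$
Then $E_\alpha f=0$, $E_\alpha(f')^2=1$ and $|f|\le1/\sigma$. Part 1 gives $\rho\le\ep\sigma$, so
$$E_\beta f=\rho+\frac{(\tau-\sigma)\rho}{2\sigma}\ge(1-\ep/2)\rho .$$
On the other hand, (\ref{bern}) gives $E_\beta f\le\sqrt{\kappa/2}+\ep\sqrt\kappa$.

3. Applying (\ref{dv}) to $4(x-p)^2$ gives $4(d^2+\tau^2)\le\kappa+(e^4-1)\sigma^2\le\kappa+2\tau^2$. \qed

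\noindent{\bf Proof of Lemma \ref{gibbs}.}
Fix a coordinate $e$ and all other entries, and regard $f$ and $w=w_e$ as functions of $a_e$. Let $x,x'$ be independent with law $\mu_e$, and put $\Gamma=|f(x)-f(x')|$ and $W=Ee^{\theta f(x)}$. Since $\log W\ge\theta Ef(x)$, the relative entropy of the conditional law of $a_e$ is at most
$$\frac{{\rm Cov}(\theta f(x),e^{\theta f(x)})}{W}\le\frac{\theta^2}{2W}E\big[\Gamma^2\max(e^{\theta f(x)},e^{\theta f(x')})\big].$$
By (\ref{two}), and by Taylor's formula with (\ref{triv}),
$$\Gamma\le C_1\frac{w(x)+w(x')}h,\qquad\Gamma\le C_1\frac{\min(w(x),w(x'))}h+\frac{C_1}{h^2}.$$
Use the first bound if $\Gamma\le2C_1/h^2$ and the second otherwise. In both cases
$$\Gamma^2\max(e^{\theta f(x)},e^{\theta f(x')})\le Ch^{-2}e^{C|\theta|/h^2}\big(w(x)^2e^{\theta f(x)}+w(x')^2e^{\theta f(x')}\big).$$
So $e$ contributes at most $C\theta^2h^{-2}e^{C|\theta|/h^2}E_\nu w_e^2$ to $J(\nu)$. Now sum over $e$. \qed

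\noindent{\bf Proof of Lemma \ref{few}.}
For (\ref{start}) we may assume $k\le n+1-k$, passing to $-A$ if necessary. As in \cite{Mec}, we use the fact that $S_j=\delta_1+\dots+\delta_j$ is a convex $\sqrt{2j}$-Lipschitz function of the entries. For $k\le r\le n-k$ put $B_r=(S_{k+r}-S_k)/r$. Then $\delta_{k+r}\le B_r\le\delta_k$, and Talagrand's inequality gives
$$\Pr[|B_r-EB_r|\ge1/2]\le Ce^{-cr}.$$
Since $\Pr[B_r\le a]\ge e^{-K}$, we have $EB_r\le a+1/2$ once $r\ge C(k+K)$. Thus $N=N_A([a+1,\infty))$ satisfies $\Pr[N\ge k+r]\le Ce^{-cr}$ for all $r\ge C(k+K)$. Hence $Ee^{cN/2}\le e^{C(k+K)}$, and (\ref{dv}) gives (\ref{start}).

For (\ref{rec}), first take any $F=F_{y,h}$ and put $N^*=N^*([y-4h,y+4h])$. Let $\nu_\theta$ be proportional to $e^{\theta F}\mu$, and let $\theta_0=c\min(h^2,h\sqrt{K/N^*})$ with $c$ small. If $|\theta|\le\theta_0$ and $\nu_\theta\in\CM_K$, then (\ref{tens}) and Lemma \ref{gibbs} give
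$$D(\nu_\theta\|\mu)\le C\theta^2N^*/h^2\le K/2 .$$
By continuity in $\theta$, this holds for all $|\theta|\le\theta_0$. We now use Herbst's argument. The function $\psi(\theta)=\log E_\mu e^{\theta(F-E_\mu F)}$ satisfies $(\psi/\theta)'=D(\nu_\theta\|\mu)/\theta^2$, so $\psi(\pm\theta_0)\le K$. By (\ref{dv}), every $\nu\in\CM_K$ satisfies
\begin{equation}\label{move}
|E_\nu F-E_\mu F|\le2K/\theta_0\le C\big(\sqrt{KN^*}/h+K/h^2\big).
\end{equation}

We may assume that $I=[a+x+5h,b-x-5h]$ is nonempty. Let $F_1=F_{a+x+4h,h}$ and $F_2=F_{b-x-4h,h}$. Then $N_A(I)\le F_1-F_2$, and $N^*\le M(x)$ for both functions. Under $\mu$ conditioned on $\delta_k\le a$ we have $F_1\le k-1$. Under $\mu$ conditioned on $\delta_k\ge b$ we have $F_2\ge k$. Both conditioned measures belong to $\CM_K$. Applying (\ref{move}) to them and to an arbitrary $\nu\in\CM_K$, we find that $E_\nu(F_1-F_2)$ is at most the right side of (\ref{rec}). \qed

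\noindent{\bf Proof of Lemma \ref{coupling}.}
{\em The construction.} Let $Y$ have law $\nu$. We expose its coordinates one at a time, in three rounds. At any moment, $\nu_e$ denotes the conditional law of $Y_e$ given the entries exposed so far.
\begin{enumerate}
\item Visit the coordinates in a uniformly random order $e_1,\dots,e_m$, independent of $Y$. At step $l$ put $\hat\kappa_l=D(\nu_{e_l}\|\mu_{e_l})$. Expose $Y_{e_l}$ if $\hat\kappa_l\le\ep^2\sigma_{e_l}^2$, and postpone $e_l$ otherwise.
\item Let $H$ be the set of indices $i$ for which the sum of $\sigma_e^2$ over the postponed $e\ni i$ exceeds $K^{3/4}$. Expose the postponed coordinates disjoint from $H$, in a fixed order.
\item Expose the remaining coordinates, in a fixed order.
\end{enumerate}

By convexity, $j_l=E\hat\kappa_l$ can only grow if we condition on more entries. Conditioning on all of $Y_{e_1},\dots,Y_{e_{l-1}}$ and using the chain rule gives the first of the following bounds. Conditioning on all entries but $Y_{e_l}$ gives the second:
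\begin{equation}\label{jl}
\sum_lj_l\le K,\qquad j_l\le J(\nu)/m .
\end{equation}
Let $V$ be the sum of $\sigma_e^2$ over all postponed coordinates. Then
\begin{equation}\label{VH}
EV\le K/\ep^2,\qquad E|H|\le2K^{1/4}/\ep^2 .
\end{equation}

Just before $Y_e$ is exposed, let $p_e+d_e$ and $\tau_e$ be the mean and standard deviation of $\nu_e$, and let $\kappa_e=D(\nu_e\|\mu_e)$. Given the random order, the next coordinate to be exposed is determined by the values already exposed. So the chain rule gives
\begin{equation}\label{chain}
E\sum_e\kappa_e=D(\nu\|\mu)\le K .
\end{equation}
If $\tau_e\ge\ep\sigma_e$, define
$$Z_e=p_e+\frac{\sigma_e}{\tau_e}(Y_e-p_e-d_e).$$
Otherwise let $Z_e$ be an independent sample from $\mu_e$. The deterministic entries of $Z$ are those of $A$. Given the past, $Z_e$ has mean $p_e$ and variance $\sigma_e^2$, and $|Z_e-p_e|\le1/\ep$.

Put $\Delta=Y-Z$ and write $\Delta_e=d_e+\xi_e$. Then $|\Delta_e|,|\xi_e|\le3/\ep$. The $\xi_e$ are martingale differences, with conditional variances
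\begin{equation}\label{ve}
v_e\le(1+C\ep)(\tau_e-\sigma_e)^2,\qquad v_e\le\tau_e^2+\sigma_e^2\le1 .
\end{equation}
In particular $E\sum_e\Delta_e^2\le2K$, by Lemma \ref{oned}(1) and (\ref{chain}).

\medskip
{\em Proof of (\ref{lind}).} Let $X$ have law $\mu$ and be independent of everything above. Starting from $X$, replace $X_e$ by $Z_e$ whenever $e$ is exposed. We bound the resulting changes in the expectation of $T=T_{y,h}$. Condition on the past and on the other entries of the current matrix, and let $g$ be $T$ as a function of the entry $e$. Let $R$ be $g$ minus its Taylor polynomial of degree two at $p_e$. Since the first two moments agree, the change is $ER(Z_e)-ER(X_e)$.

In rounds 2 and 3 its absolute value is at most $C\sigma_e^2/(\ep h^3)$, by (\ref{triv}). By (\ref{VH}), these rounds contribute at most $C\ep^{-6}K^{-1/2}\le C\ep$ in total.

In round 1, Lemma \ref{oned}(1) gives $|d_e|,|\tau_e-\sigma_e|\le\ep\sigma_e$. Hence $|Z_e-p_e|\le2$, and the conditional second moment of $\Delta_e$ is at most $\kappa_e$. Let $L_e$ be the maximum of $|g'''|$ on $[p_e-2,p_e+2]$. On this interval, $|R(x)|$ and $|R'(x)|$ are at most $L_e|x-p_e|$. Comparing $Z_e$ with $Y_e$ by Cauchy--Schwarz, and $Y_e$ with $X_e$ by (\ref{bern}), we get
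$$|ER(Z_e)-ER(X_e)|\le C\sigma_eL_e\sqrt{\kappa_e}.$$
Let $A_l$ be the current matrix just before step $l$, and let $e=e_l$. Apply (\ref{two}) with $s=X_e'-X_e$, where $X'_e$ is an independent copy of $X_e$. Squaring and averaging gives
$$\sigma_e^2L_e^2\le Ch^{-4}E_{X_e}w_e(A_l)^2 .$$
Given the past and $X$, the coordinate $e_l$ is uniform among the $m-l+1$ unvisited ones. So, by Cauchy--Schwarz, step $l$ contributes at most
$$Ch^{-2}\Big(\frac{j_l\,EN_{A_l}([y-4h,y+4h])}{m-l+1}\Big)^{1/2}.$$

Let $A_l'$ be the matrix with entries $Y_e$ at the coordinates exposed before step $l$, and $X_e$ elsewhere. Given the order, its density with respect to $\mu$ is the product of $d\nu_e/d\mu_e$ over these coordinates. By (\ref{chain}) and convexity, its law belongs to $\CM_K$. The Hoffman--Wielandt inequality now gives
$$EN_{A_l}([y-4h,y+4h])\le N^*([y-5h,y+5h])+h^{-2}E\|A_l-A_l'\|_F^2\le C/\ep^2 .$$
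Finally, let $m_0=me^{-C/\ep^2}$, with $C$ as in the assumption on $J(\nu)$. Use the second bound in (\ref{jl}) when $m-l+1\le m_0$, and Cauchy--Schwarz with the first bound otherwise. This gives
$$\sum_l\Big(\frac{j_l}{m-l+1}\Big)^{1/2}\le2\sqrt K+\sqrt{K(1+\log(m/m_0))}\le C\sqrt K/\ep .$$
Round 1 therefore contributes at most $C\ep^{-4}K^{-1/2}\le C\ep$, and (\ref{lind}) follows.

\medskip
{\em Proof of (\ref{norm}).} Split $\Delta$ into blocks according to $H$ and its complement:
$$\Delta=\begin{pmatrix}\Delta_H&G\\G^T&B+\Xi_2\end{pmatrix},\qquad G=G_0+\Xi_3 .$$
Here $\Xi_2$ has entries $\xi_e$ at the coordinates of round 2 with $\tau_e\le6\sigma_e$, and zeros elsewhere. The matrix $\Xi_3$ has entries $\xi_e$ at the coordinates of round 3 in its block, and zeros elsewhere. Put $\beta=\|B\|_F$, and let $\Pi$ be the spectral projection of $B$ for the eigenvalues larger than $\ep\beta$. Then $\Pi$ is determined before round 3, its rank is at most $\ep^{-2}$, and $B\le\beta\Pi+\ep\beta$ as quadratic forms.

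We first show that
\begin{equation}\label{small}
E\big(\|\Delta_H\|+\|\Xi_3\Pi\|_F+\|\Xi_2\|\big)\le C\ep\sqrt K .
\end{equation}
We have $\|\Delta_H\|\le3|H|/\ep$. Orthogonality of martingale differences gives $E\|\Xi_3\Pi\|_F^2\le\ep^{-2}E|H|$. So (\ref{VH}) takes care of the first two terms. For the third, condition on round 1 and build $\Xi_2$ one coordinate at a time. Suppose that $W$ is the matrix built so far and that $\xi_eU_e$ is added, with $e=\{i,j\}$. Since $W_{ij}=0$,
$$\tr(W+\xi_eU_e)^4-\tr W^4\le4\xi_e\tr(W^3U_e)+6\xi_e^2\big((W^2)_{ii}+(W^2)_{jj}\big)+2\xi_e^4 .$$
Every added entry has $v_e\le37\sigma_e^2$. By the definition of $H$, it follows that $E(W^2)_{ii}\le37K^{3/4}$ at all times. Summing over $e$ and removing the conditioning, we get
$$E\tr\Xi_2^4\le C(K^{3/4}+\ep^{-2})EV\le C\ep^{-2}K^{7/4}=C\ep^4K^2 .$$
This proves (\ref{small}).

Let $\lambda\ge0$ be the largest eigenvalue of $\left(\begin{smallmatrix}0&G\\G^T&\beta\Pi\end{smallmatrix}\right)$. Then
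\begin{equation}\label{red}
\delta_1(\Delta)\le\lambda+\ep\beta+\|\Delta_H\|+\|\Xi_2\| .
\end{equation}
Put $s_1=\|G\|_F^2$ and $s_2=\|G\Pi\|_F^2$. If $\lambda>\beta$, then $\lambda$ is an eigenvalue of the positive semidefinite matrix $G(\lambda-\beta\Pi)^{-1}G^T$, and so is at most its trace. With $u=\beta/\lambda$, this says that $\lambda^2\le s_1+s_2u/(1-u)$. Multiplying by $1-u^2$ gives
$$\lambda^2-\beta^2\le(1-u^2)s_1+(u+u^2)s_2\le(1-u^2)(s_1+s_2/2)+u^2\cdot2s_2 ,$$
where the last step is $(1-u)^2\ge0$. Thus in every case
$$\lambda^2\le\beta^2+\max(s_1+s_2/2,\ 2s_2).$$
Since $\sqrt{s_2}\le\|G_0\|_F+\|\Xi_3\Pi\|_F$, it follows that
\begin{equation}\label{lam}
\lambda\le\sqrt\Sigma+2\|\Xi_3\Pi\|_F,\qquad\beta\le\sqrt\Sigma,
\end{equation}
where
$$\Sigma=\sum_{{\rm round}\ 1}2\Delta_e^2+\sum_{{\rm round}\ 2}2B_e^2+\max\Big(\sum_{{\rm round}\ 3}\big(\Delta_e^2+\tfrac12d_e^2\big),\ \sum_{{\rm round}\ 3}2d_e^2\Big).$$

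We compare $\Sigma$ with (\ref{chain}), using (\ref{ve}) and Lemma \ref{oned}. In round 1, part 2 of that lemma shows that the conditional expectation of $2\Delta_e^2$ is at most $(1+C\ep)\kappa_e$. In round 2, either $B_e=d_e$, or $B_e=\Delta_e$ and $\tau_e>6\sigma_e$. By parts 1 and 3, the conditional expectation of $2B_e^2$ is at most $\kappa_e$. By part 1, the maximum is at most
$$(1+C\ep)\sum_{{\rm round}\ 3}\kappa_e+\Big|\sum_{{\rm round}\ 3}(\Delta_e^2-d_e^2-v_e)\Big| .$$
The last sum is a martingale, with second moment at most $E\sum_e\Delta_e^4\le CK/\ep^2$. Hence $E\Sigma\le(1+C\ep)K$. Together with (\ref{small}), (\ref{red}) and (\ref{lam}), this gives (\ref{norm}). \qed

\noindent{\bf The sharpness of the constant.}
Let the $a_{ij}$ take the values $\pm1$ with a common mean $p\in(0,1)$. F\"uredi and Koml\'os \cite{FK} proved that, as $n\to\infty$, $\delta_1(A)$ minus a deterministic centering tends in distribution to $N(0,2(1-p^2))$. Here $\lambda_1=\delta_1$ with probability tending to 1. Theorem \ref{th1} gives uniform integrability, so both variables may be centered at their means. Now let $p\to0$. For each $t\ge1$, the supremum over all $n$ and $p$ of either tail probability is at least
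$$\Pr[N(0,2)\ge t]\ge ct^{-1}e^{-t^2/4}.$$
For $\delta_n$, use $-A$. For $\delta_k$, take the direct sum of $A$ with $k-1$ all-one matrices of order $n+1$.

\section{Proof of Theorem \ref{th2}}

Inequality (\ref{goal}) was proved for every $k$. It remains to show that (\ref{ell}) holds with $\ell=C\log\log(k+15)$.

Fix an admissible triple and put $u_j=M(1+5jh_0)/K$. Lemma \ref{few}, with $h=h_0$, gives an absolute constant $C_1\ge1$ such that
$$u_0\le C_1k,\qquad u_{j+1}\le C_1(\sqrt{u_j}+1).$$
The numbers $v_j=\max(1,u_j/(4C_1^2))$ therefore satisfy $v_0\le k$ and $v_{j+1}\le\sqrt{v_j}$. For $j=\lceil\log_2\log_2(k+15)\rceil$ we get $v_j\le2$, that is,
$$M(1+5jh_0)\le8C_1^2K .$$
Since $C_0$ may be taken larger than $8C_1^2$, this is (\ref{ell}). Undoing the reductions made at the start of Section 3 gives the theorem for $\delta_k$. The statement for $\delta_{n+1-k}$ follows by considering $-A$. \qed

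\section{Concluding remarks}

\begin{itemize}
\item The constant $1/16$ is the limit of arguments that use only that $\lambda_1$ is convex and $\sqrt2$-Lipschitz. Let $x\in\{0,1\}^m$ have independent coordinates with mean $u/m$, and let $S$ be their sum. The distance from $x$ to the convex set $\{y\ge0:\sum y_i\le u\}$ is 0 if $S\le u$ and $(S-u)/\sqrt S$ otherwise. As $m\to\infty$ and then $u\to\infty$, it tends to the positive part of a standard normal variable. Rescaled to $[-1,1]^m$ and to Lipschitz constant $\sqrt2$, this convex function has limiting tail $e^{-(1/16+o(1))t^2}$.

\item Small variances do not improve the constant. In the example of Corollary \ref{rect} all variances tend to zero, and the exponent is still $(1+o(1))t^2/4$. So there are two quite different extremal cases, a dense matrix and a sparse star. This is why the proof of Lemma \ref{coupling} treats the rows in $H$ separately.

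\item We have not optimized the exponent $23/12$. We do not know whether the right side of (\ref{main}) can be replaced by $Ce^{-t^2/4}$. In particular, our results leave open whether the Krivelevich--Vu inequality holds at the endpoint $c=1/4$.

\item We expect that the term $\log\log(k+15)$ in Theorem \ref{th2} is unnecessary, but our argument does not remove it. It arises only in Section 4, and it would be enough to prove (\ref{ell}) with $\ell$ an absolute constant.
\end{itemize}

\end{document}
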